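\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\hg}{\operatorname{ht}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ba}{\backslash}
\newcommand{\e}{\varepsilon}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Ratner's theorem on abelian and nilpotent covers]{Ratner's theorem on abelian and nilpotent covers of hyperbolic manifolds with cusps}
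\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ratner's measure classification theorem for infinite measures on abelian and nilpotent covers of finite volume hyperbolic manifolds that are arithmetic or three-dimensional. It applies to every connected unipotent subgroup, and finiteness of the measure is replaced by a sharp subexponential growth condition. We also treat arbitrary covers, and we classify the joinings of horocycle flows on nilpotent covers of arithmetic surfaces with cusps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}
Let $G=\SO^\circ(n,1)$ with $n\ge3$, let $\Gamma_0<G$ be a torsion-free lattice, uniform or not, and let $\Gamma<\Gamma_0$. The space $X=\Gamma\ba G$ is the frame bundle of a cover of $\Gamma_0\ba\HH^n$. Fix a horospherical subgroup $N=\{u_s:s\in\R^{n-1}\}$ and a nontrivial connected subgroup $U<N$. Up to conjugacy, these are all the nontrivial connected unipotent subgroups of $G$.

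By Ratner's theorem \cite{Ra}, every \emph{finite} $U$-invariant ergodic measure on $X$ is \emph{homogeneous}: it is the invariant measure on a closed orbit of a closed subgroup containing $U$. On an infinite cover the natural invariant measures are infinite, and the problem is to classify Radon measures.

For abelian covers, much is known about the geodesic flow and about the case $U=N$. Local mixing was proved by Oh and Pan \cite{OP} over a compact base, and by Pan \cite{Pan} over surfaces with cusps. Horospherical measures were constructed and classified in \cite{BL,Sa1,LS,OP,LL}. For $U\ne N$, there are results on the ergodicity of the Burger--Roblin measure \cite{MO1}. In products of two groups there are classifications of joinings \cite{MO2,PanJ}, and of Radon measures when one factor is compact and the other is geometrically finite \cite{MO3}. We know of no classification theorem for infinite measures invariant under a non-horospherical $U$ on an abelian cover of a hyperbolic manifold.

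We prove one under the following condition, which is a bound on the wandering rate in the sense of \cite{Aa}. Put $N_T=\{u_s:|s|\le T\}$.

\begin{defn}
A Radon measure $\mu$ on $X$ is \emph{tempered} if there is a compact set $E$ with $\mu(E)>0$ such that
\begin{equation}\label{temp}
\mu(EN_T)=T^{o(1)}\qquad\text{as }T\to\infty .
\end{equation}
\end{defn}

The set $N_T$ has diameter $O(\log T)$ in $G$. So every nonzero measure of subexponential growth, $\mu(B(x_0,R))=e^{o(R)}$, is tempered. The Haar measure of a nilpotent cover is tempered even when a cusp unwraps and the volume grows exponentially (Lemma \ref{haar}).

\begin{thm}\label{main}
Suppose that $n=3$ or that $\Gamma_0$ is arithmetic. Let $\Gamma\triangleleft\Gamma_0$ have nilpotent quotient, for instance $\Z^d$. Then every tempered $U$-invariant ergodic Radon measure on $\Gamma\ba G$ is homogeneous.

More precisely, it is the invariant measure either on a compact torus inside an $N$-orbit, or on a closed orbit of a conjugate of $\SO^\circ(k+1,1)\times C'$, where $k\ge\dim U$ and $C'<\SO(n-1-k)$ is closed.
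\end{thm}

The growth condition is sharp. On a $\Z^d$-cover of a closed manifold, the Babillot--Ledrappier measure $\mathsf m_\chi$ attached to a nonzero homomorphism $\chi:\Z^d\to\R$ is $N$-ergodic \cite{OP} and is not homogeneous. It satisfies $\mathsf m_\chi(EN_T)\ll T^{O(\|\chi\|)}$. Hence $T^{o(1)}$ cannot be replaced by $O(T^\e)$ for any $\e>0$.

\begin{exmp}
Let $X$ be the frame bundle of the infinite cyclic cover of a hyperbolic knot complement, and let $\dim U=1$. Up to a scalar, a tempered ergodic measure is one of the following: the Haar measure; an $N$-translate of the invariant measure on the frames tangent to a lift of a totally geodesic surface of finite area; or the length measure on a periodic $U$-orbit.
\end{exmp}

The main step in the proof holds for all lattices and all covers, regular or not. It reduces the classification to the horospherical case.

\begin{thm}\label{general}
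Let $\Gamma$ be any subgroup of any torsion-free lattice $\Gamma_0<G$. Let $\mu$ be a tempered $U$-invariant ergodic Radon measure on $\Gamma\ba G$ which is not the invariant measure on a compact torus inside an $N$-orbit. Then there are $k\ge\dim U$ and a conjugate $L$ of $\SO^\circ(k+1,1)\times\SO(n-1-k)$ containing $U$ such that:
\begin{enumerate}
\item $\mu$ is invariant under the horospherical subgroup $L\cap N$ of $L$;
\item $\mu$ is carried by a single orbit $xL$;
\item the stabilizer of $x$ in $L$ has the maximal critical exponent $k$.
\end{enumerate}
\end{thm}

\subsection{Joinings of horocycle flows}
Let $\Gamma_1,\Gamma_2<\PSL_2(\R)$ be discrete and let $X_i=\Gamma_i\ba\PSL_2(\R)$. A \emph{joining} is a Radon measure on $X_1\times X_2$, invariant under the diagonal horocycle flow $(u_s,u_s)$, whose marginals are finite positive multiples of the Haar measures. Pan \cite{PanJ} classified joinings for $\Z$- and $\Z^2$-covers of compact surfaces. Over an arithmetic base we allow cusps and any nilpotent deck group.

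\begin{thm}\label{join}
For $i=1,2$, let $\Lambda_i<\PSL_2(\R)$ be a torsion-free arithmetic lattice, and let $\Gamma_i\triangleleft\Lambda_i$ have infinite nilpotent quotient. For every ergodic joining $\mu$ there are $b\in\PSL_2(\R)$ and $s\in\R$ with the following properties. The group $\Delta=\Gamma_1\cap b\Gamma_2b^{-1}$ has finite index in $\Gamma_1$ and in $b\Gamma_2b^{-1}$, and $\mu$ is the image of a Haar measure on $\Delta\ba\PSL_2(\R)$ under
\[
\Delta h\mapsto(\Gamma_1h,\ \Gamma_2b^{-1}hu_s).
\]
\end{thm}

This includes the homology cover of the thrice punctured sphere, the basic example of \cite{Pan}.

\subsection{About the proof of Theorem \ref{main}}
Ratner's method \cite{Ra,MT} produces new invariance from the polynomial divergence of two nearby orbits. For an infinite measure, the orbits must return to a compact set at the scale at which they diverge. In \cite{FS,MO2,PanJ} this window property comes from an explicitly known measure. Here no such measure is available. We show that \eqref{temp} makes the return times equidistribute at a set of scales of density one (Proposition \ref{regular}).

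A given pair of orbits may still diverge at an exceptional scale, so we count all pairs at once. Suppose that $U$ is the largest connected subgroup of $N$ preserving $\mu$, and let $k=\dim U$. Then a set of positive measure splits into $T^{k+\e}$ classes of points whose orbits stay together up to time $T$ (Proposition \ref{cover}). A slightly longer orbit visits one class many times. This gives many elements of $\Gamma$ that almost preserve a $(k+1)$-plane. Their entries are algebraic, so they preserve a plane exactly, and this proves Theorem \ref{general}.

To deduce Theorem \ref{main}, we show that the plane has finite volume in the base. For non-arithmetic $3$-manifolds this uses a theorem from Solan's preprint \cite{So}. We then treat the horospherical case.

Several ideas are borrowed. The closing argument follows the principle used in \cite{EMV,LM}. That almost full dimension along $U$ forces almost invariance is also the theme of \cite{So}. The use of short loops to obtain invariance under the geodesic flow comes from \cite{Sa2,LL}, and the use of the center of the deck group goes back to \cite{Ba}.

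\subsection{On the generalization of Theorem \ref{main}}
We do not prove Theorem \ref{main} for non-arithmetic lattices with $n\ge4$. The only missing step is to show that a $(k+1)$-plane whose stabilizer in $\Gamma_0$ has critical exponent $k$ projects to a submanifold of finite volume.

\section{Preparations: regular scales and cusp excursions}

\subsection{Notation}
We use the model $\HH^n=\R^{n-1}\times\R_{>0}$ with $o=(0,1)$. The element $u_s$ is translation by $s$, the group $A$ consists of the dilations, and $a$ is dilation by $2$. Let $M=\SO(n-1)$ and let $P=MAN$ be the stabilizer of $\infty$. Let $N^-=\{u_r^-\}$ be the opposite horospherical subgroup. Thus
\[
a^{-1}u_sa=u_{s/2},\qquad a^{-1}u^-_ra=u^-_{2r}.
\]
We fix a left invariant metric on $G$. The image of $\mu$ under $x\mapsto xg$ is written $\mu g$.

After conjugating by $M$, we have $U=\{u_s:s\in\R^k\}$. Put $U_T=U\cap N_T$, and let $V<N$ be the orthogonal complement of $U$. The identity component of the stabilizer of the plane $\Pi_0=\R^k\times\R_{>0}$ is
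\[
L=H\times C,\qquad H=\SO^\circ(k+1,1),\quad C=\SO(n-1-k).
\]
Put $M_H=M\cap H$ and $U^-=N^-\cap H$. Write $\mathfrak g=\mathfrak l\oplus\mathfrak r$, where $\mathfrak r$ is the orthogonal complement of $\mathfrak l$ for the Killing form.

Fix a $\Gamma_0$-invariant family of open horoballs, at mutual distance at least $1$, whose complement is cocompact. The family is empty if $\Gamma_0$ is uniform. For $x=\Gamma g$, let $\dep(x)=\dep(g)$ be the distance from $go$ to that complement. We call $x$ \emph{cuspidal} if $g\infty$ is the base point of one of the horoballs.

\subsection{Tempered measures}
The first lemma holds also for $n=2$, and it includes the case $L=G$.

\begin{lem}\label{haar}
Suppose that $\Gamma\triangleleft\Gamma_0$ has nilpotent quotient and that $x_0L\subset X$ projects to an orbit of finite volume in $\Gamma_0\ba G$. Then the $L$-invariant measure on $x_0L$ is tempered.
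\end{lem}

\begin{proof}
On the finite volume orbit, the depth has an exponential tail. By the Borel--Cantelli lemma there is a compact set $E$ of positive measure on which $\dep(xa^j)\ll\log(j+2)$ for all $j\ge0$. An element of $\Gamma_0$ moving $o$ by at most $R$ has word length $e^{O(R+1)}$, and $\Gamma_0/\Gamma$ has polynomial growth. Hence $Ea^jN_1$ lies over $j^{O(1)}$ deck translates of a Dirichlet domain, each of which carries bounded measure. Now use $EN_{2^j}=Ea^jN_1a^{-j}$.
\end{proof}

From now on $\mu$ is a tempered $U$-invariant ergodic Radon measure, and $E$ is as in \eqref{temp}.

\begin{lem}\label{atom}
If some $P$-orbit has positive measure, then $\mu$ is the invariant measure on a compact torus inside an $N$-orbit.
\end{lem}

\begin{proof}
The orbit $\Gamma gP$ has full measure. It is a copy of $\Lambda\ba P$, where $\Lambda=g^{-1}\Gamma g\cap P$. If $\Gamma g$ is not cuspidal, then $\Lambda$ is trivial or is generated by a loxodromic element, so $U$ acts freely and properly on $\Lambda\ba P$. Then $\mu$ is Lebesgue measure on one free $U$-orbit, contrary to \eqref{temp}.

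If $\Gamma g$ is cuspidal, then $\Lambda$ has finite image in $P/N$ by Bieberbach's theorem. So $\mu$ lives on one $N$-orbit. This orbit is closed, since it covers a compact orbit in $\Gamma_0\ba G$. It is an abelian group on which $U$ acts by translations, so $\mu$ is Haar measure on a coset of the closure of $U$. That closure is compact by \eqref{temp}.
\end{proof}

We assume from now on that every $P$-orbit is null. Then almost every point is non-cuspidal and has trivial stabilizer in $U$. The rest of this section uses only these two facts and the bound $\mu(EU_T)=T^{o(1)}$.

\begin{lem}\label{BC}
Let $c>0$ and let $Z_j\subset E$ be measurable sets such that
\[
\vol\{s\in\R^k:|s|\le2^j,\ yu_s\in Z_j\}\ll2^{(k-c)j}
\]
uniformly in $y\in X$. Then almost every point lies in only finitely many $Z_j$.
\end{lem}

\begin{proof}
Integrating over $y\in EU_{2^j}$ gives $2^{kj}\mu(Z_j)\ll2^{(k-c)j}\mu(EU_{2^j})$. Hence $\sum_j\mu(Z_j)<\infty$.
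\end{proof}

In particular, for every measurable $E'\subset E$ and almost every $x\in E'$,
\begin{equation}\label{rec}
\vol\{|s|\le T:xu_s\in E'\}=T^{k-o(1)}.
\end{equation}
To see this, let $Z_j$ consist of the $x\in E'$ for which the left side at $T=2^{j+1}$ is at most $2^{(k-c)j}$.

\subsection{Regular scales}
Let $f_E=1_E/\mu(E)$, and let $m(x,j)$ be the mean of $f_E(xu_{2^js})$ over $|s|\le1$. When $m(x,j)>0$, define a Radon measure on $\R^k\times X$ by
\[
\lambda_{x,j}(\Phi)=\frac1{m(x,j)}\int_{\R^k}\Phi(s,xu_{2^js})\,ds .
\]
We give Radon measures the topology of convergence on compactly supported continuous functions. It is metrizable.

\begin{prop}\label{regular}
For almost every $x\in E$ and every neighborhood $\mathcal W$ of $\Leb\otimes\mu$, the set of $j\in\mathbb N$ with $\lambda_{x,j}\in\mathcal W$ has density one.
\end{prop}

\begin{proof}
\textbf{\textit{Step 1}}. We show that for almost every $x$, every $f\in C_c(X)$ and every Lipschitz function $\psi$ supported in $\{|s|\le R\}$,
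\begin{equation}\label{step1}
\int\psi(s)\,\bigl(f-\mu(f)f_E\bigr)(xu_{Ts})\,ds=o\Bigl(\int_{|s|\le R+1}f_E(xu_{Ts})\,ds\Bigr).
\end{equation}
We use Hochman's ratio ergodic theorem for free ergodic $\R^k$-actions \cite{Ho}: for $\varphi\in L^1(\mu)$ and almost every $x$,
\[
\int_{U_T}\varphi(xu)\,du\Big/\int_{U_T}f_E(xu)\,du\longrightarrow\mu(\varphi).
\]
It allows us to restrict to a countable dense family of functions $f$. By ergodicity and the Hahn--Banach theorem, $f-\mu(f)f_E$ is a finite sum of coboundaries $\varphi(\,\cdot\,u_r)-\varphi$ with $\varphi\in L^1(\mu)$, plus a remainder of arbitrarily small $L^1$ norm. For large $T$, a coboundary contributes at most
\[
\operatorname{Lip}(\psi)\,|r|\,T^{-1}\int_{|s|\le R+1}|\varphi|(xu_{Ts})\,ds .
\]
Apply the ratio theorem to $|\varphi|$ and to the absolute value of the remainder. This gives \eqref{step1}.

\textbf{\textit{Step 2}}. Fix $R,\eta>0$. Call $i$ \emph{even} for $x$ if there is $m>0$ such that
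\[
\Bigl|\int\psi(s)1_E(xu_{2^is})\,ds-m\int\psi\Bigr|\le\eta m
\]
for all $1$-Lipschitz $\psi$ supported in $\{|s|\le R\}$. By \eqref{step1}, it suffices to show that the uneven $i$ have density zero for almost every $x\in E$.

Choose an integer $b$ with $2^b\ge4kR$, then a large integer $J$ and a small $\eta'>0$. Fix $\e\in(0,1)$ and a residue class modulo $J$. Let $Z_j$ be the set of $x\in E$ having at least $\e j$ uneven $i\le j$ in this class. We check the hypothesis of Lemma \ref{BC}.

Fix $y$, and let $\sigma$ be Lebesgue measure restricted to $\{s:yu_s\in E\}$. Take nested grids of cubes with sides $2^{i+b}$, where $-J\le i\le j$ runs through the residue class, and translate them by a uniformly random vector. Call a cube \emph{balanced} if each of its $2^{kJ}$ children has $\sigma$-mass within a factor $1\pm\eta'$ of the average. Our choice of $J$ and $\eta'$ is such that $i$ is even for $yu_s$ whenever $B(s,2^iR)$ lies in a balanced cube of side $2^{i+b}$ and of positive mass.

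That ball lies in a single cube with probability at least $1/2$. So for almost every $s$ with $yu_s\in Z_j$, the expected number of unbalanced cubes containing $s$ is at least $\e j/2$. This number is at most $j+1$, so it is at least $\e j/4$ with probability at least $\e/8$.

For every cube $Q$, the Cauchy--Schwarz inequality gives
\[
\sum_{Q'\text{ child of }Q}\sqrt{\sigma(Q')\vol(Q')}\le\sqrt{\sigma(Q)\vol(Q)}.
\]
If $Q$ is unbalanced, the right side improves by a factor $\theta=\theta(k,J,\eta')<1$. Iterate this and use $\sigma\le\vol$. For every position of the grids, the points of $B(0,2^j)$ lying in at least $\e j/4$ unbalanced cubes have $\sigma$-mass $O(\theta^{\e j/4}2^{kj})$. Averaging over the grids gives
\[
\vol\{|s|\le2^j:yu_s\in Z_j\}\ll\e^{-1}\theta^{\e j/4}2^{kj},
\]
as required.
\end{proof}

\subsection{Cusp excursions}

\begin{lem}\label{cusp}
There is $D>0$ such that for almost every $x\in E$:
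\begin{enumerate}
\item $\dep(xa^j)=o(j)$;
\item the set of $j$ with $\dep(xa^j)\le D$ has positive lower density.
\end{enumerate}
\end{lem}

\begin{proof}
Given a non-cuspidal point $y=\Gamma g$, move the horoballs by $g^{-1}$. Then $yu_sa^j$ corresponds to the point $(s,2^j)$, and each horoball is a Euclidean ball, of diameter $d$ say, tangent to the boundary at some $\xi\in\R^{n-1}$. The horoball is $\{\beta<1\}$, and the depth in it is $-\log\beta$, where
\[
\beta(s,t)=\frac{t^2+|s-\xi|^2}{d\,t}.
\]

(1) Let $B\subset\R^k$ be a ball such that $B\times\{2^j\}$ is not contained in one horoball. The sets $B\cap\{\beta(\cdot,2^j)<1\}$ are convex and disjoint. On each nonempty one, the quadratic polynomial $\beta(\cdot,2^j)$ has supremum $1$. The Remez inequality for convex bodies \cite{BG} says that $\{\beta<\eta\}$ has relative volume $O(\eta^{1/2})$ in it. So the points of $B\times\{2^j\}$ of depth greater than $\e j$ have relative volume $O(e^{-\e j/2})$.

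Apply Lemma \ref{BC} at the scale $4^j$. For almost every $x\in E$ and all large $j$, if $\dep(xa^j)>\e j$, then one horoball contains all the points $(s,2^j)$ with $s\in\R^k$ and $|s|\le4^j$. For this horoball $d\ge8^j$ and $|\xi|^2\le2^jd$, so $\beta(0,4^j)\le2^{1-j}$. If $\e<1/4$, it follows that $\dep(xa^{2j})>2\e j$, in the same horoball. Iterating and using convexity, the whole vertical ray above $(0,2^j)$ lies in that horoball. This is impossible, so $\dep(xa^j)\le\e j$ for all large $j$.

(2) Call $i$ \emph{slow} if $\dep(xa^{i+1})-\dep(xa^i)<\log(3/2)$. These increments are at least $-\log2$, so by (1) the slow $i$ have lower density greater than $1/3$. Take a large integer $J$ and put $D=J+k$. It suffices to show that the slow $i$ with $\dep(xa^i)>D$ have upper density at most $1/4$.

Use nested grids with sides $2^i$, where $i$ runs through a residue class modulo $J$. Suppose that $i$ is slow for $yu_s$ and that $\dep(yu_sa^i)>D$. The formula for $\beta$ gives $|s-\xi|<3\cdot2^i$ for the horoball in question. This horoball contains $Q\times\{2^{i+J}\}$, where $Q$ is the cube of side $2^{i+J}$ containing $s$. So it is determined by $Q$, and $s$ lies in one of at most $7^k$ children specified by $Q$.

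The proportion of points for which this happens at a quarter or more of $m$ consecutive levels is at most $2^m(7^k2^{-kJ})^{m/4}$. For large $J$ this decays exponentially in $m$, and Lemma \ref{BC} finishes the proof.
\end{proof}

\section{Drift and closing}

In this section we prove Theorem \ref{general}. Let $S=\{g\in G:\mu g=\mu\}$. We replace $U$ by the identity component of $S\cap N$, and adjust $k$ and the notation accordingly. The measure is still ergodic, and now $S\cap V$ is discrete.

Let $S_1$ be the identity component of $S\cap VAM_H$. After replacing $\mu$ by $\mu v$ for some $v\in V$, we may assume that
\begin{equation}\label{normal}
S_1\subset VM_H\qquad\text{or}\qquad S_1\subset AM_H .
\end{equation}
Indeed, suppose that the Lie algebra $\mathfrak s_1$ contains an element $Y$ with nonzero $\mathfrak a$-component. Since $M_H$ commutes with $V$, conjugation by $V$ moves $Y$ into $\mathfrak a\oplus\mathfrak m_H$. Then $\operatorname{ad}Y$ is a nonzero real scalar on $\mathfrak v$, and has imaginary spectrum on $\mathfrak a\oplus\mathfrak m_H$. So $\mathfrak s_1$ is the sum of its intersections with these two spaces, and $\mathfrak s_1\cap\mathfrak v=0$.

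\subsection{Comparing two orbits at a regular scale}
The group $L$ acts on $\R^k\cup\{\infty\}$ by M\"obius maps. If $\ell=(\ell_H,\ell_C)\in L$ and $\ell(s)\ne\infty$, then
\[
\ell u_s\in u_{\ell(s)}\,z_\ell(s)\,U^-,\qquad z_\ell(s)=\bigl(D\ell_H(s),\ell_C\bigr)\in AM_H\times C .
\]
Here $AM_H$ is identified with the group of orientation preserving linear similarities of $\R^k$. For $w\in\mathfrak r$, let $Q_w(s)\in\mathfrak v$ be the component of $\Ad(u_{-s})w$ on which $\Ad(a)$ acts by $2$. It is the value at $s$ of the conformal vector field $w$, which is normal to $\R^k$. Thus $Q_w$ is a polynomial on $\R^k$. It vanishes identically only if $w$ is tangent to $\R^k$, that is, only if $w=0$.

\begin{lem}\label{transport}
Let $x_i,x_i'\in X$ and $j_i\to\infty$. Suppose that there are $m_i,m_i'>0$ and a nonzero Radon measure $\mu'$ such that
\[
\frac1{m_i}\int\delta_{(s,\,x_iu_{2^{j_i}s})}\,ds\to\Leb\otimes\mu,\qquad
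\frac1{m_i'}\int\delta_{(s,\,x'_iu_{2^{j_i}s})}\,ds\to\Leb\otimes\mu'.
\]
Suppose also that $x_i'a^{j_i}=x_ia^{j_i}\exp(2^{-j_i}w_i)\ell_i$, where $w_i\to w$ in $\mathfrak r$ and $\ell_i\to\ell$ in $L$. Then $m_i'/m_i$ tends to some $\kappa\in(0,\infty)$, and
\[
\mu\,\exp\bigl(Q_w(\ell(s))\bigr)z_\ell(s)=\kappa\mu'\qquad\text{whenever }\ell(s)\neq\infty .
\]
\end{lem}

\begin{proof}
Write $j=j_i$ and $\ell_iu_s=u_{\ell_i(s)}z_{\ell_i}(s)u^-$. Then
\begin{equation}\label{shear}
a^j\exp(2^{-j}w_i)\ell_i\,a^{-j}\,u_{2^js}=u_{2^j\ell_i(s)}\,q_i(s),
\end{equation}
where
\[
q_i(s)=\exp\bigl(2^{-j}\Ad(a^ju_{-\ell_i(s)})w_i\bigr)\,z_{\ell_i}(s)\,a^ju^-a^{-j}.
\]
So $x_i'u_{2^js}=x_iu_{2^j\ell_i(s)}q_i(s)$. On $O=\{s:\ell(s)\ne\infty\}$, the maps $q_i$ converge locally uniformly to $q(s)=\exp(Q_w(\ell(s)))z_\ell(s)$.

Let $\Phi\in C_c(O\times X)$. In $\int\Phi(s,x_i'u_{2^js})\,ds$, change variables by $\ell_i$, apply the first hypothesis, and change variables back by $\ell$. The test functions involved converge uniformly and have a common compact support. We obtain
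\[
m_i'\Bigl(\iint\Phi\,d\mu'\,ds+o(1)\Bigr)=m_i\Bigl(\iint\Phi(s,yq(s))\,d\mu(y)\,ds+o(1)\Bigr).
\]
Choosing $\Phi$ with both integrals positive shows that $\kappa$ exists. Letting $\Phi$ vary gives $\mu q(s)=\kappa\mu'$ for almost every $s\in O$, and hence for all $s\in O$ by continuity.
\end{proof}

We view $G$ as a group of matrices acting on $\R^{n,1}$. Let $\pi$ be the orthogonal projection onto the Lorentzian subspace spanned by $\Pi_0$, and put
\[
\omega(p)=\|p\pi p^{-1}-\pi\|.
\]
For $p\in N^-P$, define $r(p)\in\R^{n-1}$ by $p\in u^-_{r(p)}P$. Fix a small $\rho>0$. Call $g\in G$ \emph{$j$-small} if $d(g,e)\le\rho$ and $p=a^{-j}ga^j$ satisfies
\[
|r(p)|\le\rho,\qquad\omega(p)\le2^{-j}.
\]
Conjugation by $a^{-j}$ does not expand $P$, so $d(p,e)=O(\rho)$. Hence $p=\exp(w)\ell$ with $\ell\in L$ near $e$, $w\in\mathfrak r$ and $|w|\asymp\omega(p)$.

\begin{lem}\label{nodrift}
For every $\eta>0$ there are $\rho_1>0$, $j_1\in\mathbb N$ and a neighborhood $\mathcal W$ of $\Leb\otimes\mu$ with the following property. Suppose that $j\ge j_1$, that $g$ is $j$-small with $d(g,e)\le\rho_1$, and that $\lambda_{x,j},\lambda_{xg,j}\in\mathcal W$. Then $\omega(a^{-j}ga^j)\le\eta2^{-j}$.
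\end{lem}

\begin{proof}
Otherwise we obtain sequences as in Lemma \ref{transport}, with $\mu'=\mu$, $x_i'=x_ig_i$, $g_i\to e$ and $w\ne0$. The $P$-component of $a^{-j_i}g_ia^{j_i}$ tends to $e$, so $\ell\in U^-$. Thus $\ell(0)=0$ and $z_\ell(0)=e$. At $s=0$, \eqref{shear} says that $g_iq_i(0)^{-1}\in U$. In the limit $\exp Q_w(0)\in U\cap V$, so $Q_w(0)=0$.

Therefore $q(0)=e$ and $\kappa=1$. By connectedness, $q(s)\in S_1$ for $s$ near $0$. If $\ell=e$, then $q(s)=\exp Q_w(s)$ lies in the discrete group $S\cap V$, so $Q_w=0$. If $\ell\ne e$, then the $A$-component of $z_\ell(s)$ is not constant. So $S_1\subset AM_H$ by \eqref{normal}, and again $Q_w=0$. Both cases contradict $w\neq0$.
\end{proof}

\subsection{A covering estimate}

\begin{prop}\label{cover}
For every $\e>0$ there are $J\in\mathbb N$ and a compact set $F\subset G$ of diameter at most $\rho$, whose image in $X$ is a subset of $E$ of positive measure, such that:
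\begin{enumerate}
\item for all large $j$, we have $\dep(ga^j)\le\e j$ for every $g\in F$;
\item for all large $j\in J\mathbb N$, the set $F$ splits into at most $2^{(k+\e)j}$ classes such that $g^{-1}g'$ is $j$-small whenever $g$ and $g'$ are in the same class.
\end{enumerate}
\end{prop}

\begin{proof}
We first describe how to refine a class at time $j$ into classes at time $j+J$. Fix $g_0$ in the class and put $p(g)=a^{-j}g_0^{-1}ga^j$. For $g,g'$ in the class, the element
\[
p'=a^{-j-J}g^{-1}g'a^{j+J}=a^{-J}p(g)^{-1}p(g')a^J
\]
satisfies
\begin{align*}
|r(p')|&\le c_1\,2^J\,|r(p(g))-r(p(g'))|,\\
\omega(p')&\le c_1\,4^J\,\|p(g)\pi p(g)^{-1}-p(g')\pi p(g')^{-1}\|,
\end{align*}
with $c_1$ independent of $j$ and $J$. So it is enough to sort the class by the value of $r(p(g))$, to precision $\rho2^{-J}/c_1$, and by the value of $p(g)\pi p(g)^{-1}$, to precision $2^{-j}8^{-J}/c_1$.

The vectors $r(p(g))$ lie within $O(2^{-j})$ of a bounded subset of $\R^k$. For large $j$, the first sorting therefore needs $O(2^{kJ})$ parts. The matrices $p(g)\pi p(g)^{-1}$ lie within $2^{-j}$ of $\pi$, so the second needs $2^{O(J)}$ parts.

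Take $\rho_1\le\rho$, $j_1$ and $\mathcal W$ from Lemma \ref{nodrift}, with $\eta=8^{-J}/(2c_1)$. Suppose that $j\ge j_1$, that the class has diameter at most $\rho_1$, and that $\lambda_{\Gamma g,j}\in\mathcal W$ for all $g$ in it. Then the second sorting is unnecessary.

By Proposition \ref{regular}, Lemma \ref{cusp} and Egorov's theorem, we can choose $F$ of diameter at most $\rho_1$, with image of positive measure in $E$, such that (1) holds and
\[
\#\{i\le j:\lambda_{\Gamma g,i}\notin\mathcal W\}=o(j)\qquad\text{uniformly for }g\in F.
\]
Given $j\in J\mathbb N$, first sort $F$ by the set of multiples $i\le j$ of $J$ at which $\lambda_{\Gamma g,i}\in\mathcal W$. This gives $O(2^{j/J})$ parts. At a fixed large initial time, compactness splits each part into a bounded number of classes. Refining step by step up to time $j$ gives
\[
O\Bigl(2^{j/J}\,(c_2\,2^{kJ})^{j/J}\,2^{O(J)\,o(j)}\Bigr)
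\]
classes, with $c_2$ independent of $J$. This proves (2) if $J$ was chosen large enough.
\end{proof}

\subsection{Closing up}
Since $n\ge3$, we may conjugate $\Gamma_0$ so that its matrix entries lie in a real number field \cite{GR,Rag}.

\begin{lem}\label{liouville}
There is $D_0>0$ with the following property. Let $R\ge1$, and let $\Sigma\subset\Gamma_0$ consist of elements moving $o$ by at most $R$. If a matrix $B$ satisfies $\|\gamma B-B\gamma\|\le\eta$ for all $\gamma\in\Sigma$, then some matrix $B'$ with $\|B'-B\|\le e^{D_0R}\eta$ commutes with $\Sigma$.
\end{lem}

\begin{proof}
Put $\hg(\gamma)=\sum_v\log^+\|\gamma\|_v$, the sum over all places of the number field, using operator norms. This function is subadditive. We claim that
\begin{equation}\label{height}
\hg(\gamma)\ll1+d(o,\gamma o).
\end{equation}
A cusp group has a unipotent free abelian subgroup of finite index. So on a cusp group $\hg(\gamma)\ll\log(2+\text{word length of }\gamma)$, which gives \eqref{height} there.

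For general $\gamma$, cut the segment $[o,\gamma o]$ where it enters or leaves a horoball, and at unit intervals outside the horoballs. This writes $\gamma$ as a product of $O(1+d(o,\gamma o))$ factors, each in a fixed finite set or in one of finitely many cusp groups. Their displacements of $o$ add up to $O(1+d(o,\gamma o))$. This proves \eqref{height}.

Now consider the linear system $\gamma B'=B'\gamma$, $\gamma\in\Sigma$. Its coefficients are $e^{O(R)}$ in absolute value. A nonzero minor of maximal size involves at most $(n+1)^2$ of the elements $\gamma$. By \eqref{height} and the product formula, it is at least $e^{-O(R)}$ in absolute value. Cramer's rule gives $B'$.
\end{proof}

We write $\delta(\Delta)$ for the critical exponent of $\Delta$.

\begin{lem}\label{count}
Let $\Delta$ be a torsion-free discrete group of isometries of $\HH^{k+1}$. Put $\delta_*=\max(\delta(\Delta),k/2)$ and $\nu(y)=\#\{\gamma\in\Delta:d(y,\gamma y)\le2\}$. Then for $R\ge1$,
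\[
\#\{\gamma\in\Delta:d(\gamma y,y')\le R\}\ll_k R^2e^{\delta_*R}\sqrt{\nu(y)\nu(y')}.
\]
\end{lem}

\begin{proof}
The bottom of the spectrum of $\Delta\ba\HH^{k+1}$ is $\delta_*(k-\delta_*)$ \cite{Su}. So the spherical functions occurring in $L^2(\Delta\ba\HH^{k+1})$ are $O((1+r)e^{(\delta_*-k)r})$ at distance $r$. Hence integration over balls of radius $R+2$ is an operator of norm $O(R^2e^{\delta_*R})$. Pair it with the periodizations of the indicator functions of the unit balls at $y$ and $y'$. Their squared norms are $O(\nu(y))$ and $O(\nu(y'))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Assertion (1) holds by our choice of $U$. Fix a small $c>0$ depending only on $\Gamma_0$, and let $\e$ be much smaller than $c$. Take $F$ and $J$ from Proposition \ref{cover}, and let $E'$ be the image of $F$. Let $g\in F$ be such that $x=\Gamma g$ satisfies \eqref{rec}. Below, $j$ is a large multiple of $J$ and $g_j=ga^j$.

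\textbf{\textit{Step 1}}. \emph{Many elements almost preserve $g\Pi_0$.} By \eqref{rec}, there is a $1$-separated set of at least $2^{(k+kc-\e)j}$ vectors $s\in\R^k$ with $|s|\le2^{(1+c)j}$ and $gu_s\in\Gamma f_s$ for some $f_s\in F$. At least $2^{(kc-2\e)j}$ of the $f_s$ lie in one class. Fix one of them, $f_{s_0}$. For each $f_s$ in this class there is $\gamma_s\in\Gamma$ with
\[
gu_s=\gamma_s\,gu_{s_0}\,f_{s_0}^{-1}f_s .
\]
The $\gamma_s$ are distinct, since $\gamma_s=\gamma_{s'}$ would give $d(u_{s'-s},e)\le\rho$. Let $\Sigma_j$ be the set of these elements. We have
\begin{equation}\label{gamma}
g_j^{-1}\gamma_sg_j=u_{2^{-j}s}\;p_s\;u_{-2^{-j}s_0},\qquad p_s=a^{-j}f_s^{-1}f_{s_0}a^j,
\end{equation}
where $p_s$ is bounded and $\omega(p_s)\le2^{-j}$. Since $U$ commutes with $\pi$, the matrix \eqref{gamma} has norm $2^{O(cj)}$, and its commutator with $\pi$ has norm at most $2^{-j+O(cj)}$. The same bounds hold for $g_j^{-1}\Sigma_{j+J}\,g_j$.

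\textbf{\textit{Step 2}}. \emph{They preserve a plane exactly.} Write $g_j=\gamma'h$ with $\gamma'\in\Gamma_0$ and $d(o,ho)\le\e j+O(1)$. Apply Lemma \ref{liouville} to $\gamma'^{-1}(\Sigma_j\cup\Sigma_{j+J})\gamma'$ and $B=h\pi h^{-1}$, with $R=O(cj)$. If $c$ is small, we get a matrix within $2^{-j/2}$ of $\pi$ that commutes with $g_j^{-1}(\Sigma_j\cup\Sigma_{j+J})g_j$.

Its spectral projection for the eigenvalues near $1$ is within $O(2^{-j/2})$ of $\pi$. The range of this projection is therefore a Lorentzian subspace of dimension $k+2$. So $\Sigma_j\cup\Sigma_{j+J}$ preserves a $(k+1)$-plane $\Pi_j$, and $g_j^{-1}\Pi_j$ is $O(2^{-j/2})$-close to $\Pi_0$ in the Grassmannian.

\textbf{\textit{Step 3}}. \emph{The plane does not depend on $j$.} Put
\[
y=gu_{s_0}a^jo,\qquad y'=ga^{\lceil(1+c)j\rceil}o .
\]
These points lie on $g\Pi_0$, within $O(cj)$ of $g_jo$. For small $c$ they are therefore within distance $1$ of $\Pi_j$. Their depths are $O(\e j)$ by Proposition \ref{cover}(1), so only $2^{O(\e j)}$ elements of $\Gamma_0$ move either of them by at most $4$. By \eqref{gamma}, $\gamma_sy$ is at bounded distance from $gu_sa^jo$. Hence
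\[
d(\gamma_sy,y')\le cj\log2+O(1).
\]
Apply Lemma \ref{count} to $\Delta_j=\langle\Sigma_j\rangle$ acting on $\Pi_j$, and to the projections of $y$ and $y'$. Since $\#\Sigma_j\ge2^{(kc-2\e)j}$, we get
\begin{equation}\label{expo}
\delta(\Delta_j)\ge k-O(\e/c)>k-\tfrac12 .
\end{equation}
A discrete group of isometries of $\HH^{k+1}$ that is elementary, or preserves a proper totally geodesic subspace, has exponent at most $\max(k/2,k-1)$. So $\Delta_j$ is non-elementary and its limit set spans $\Pi_j$. In particular, $\Pi_j$ is the only $(k+1)$-plane that $\Delta_j$ preserves. But $\Sigma_{j+J}$ preserves both $\Pi_j$ and $\Pi_{j+J}$. Hence $\Pi_j$ equals a fixed plane $\Pi$ for all large $j$.

\textbf{\textit{Step 4}}. \emph{Conclusion.} By Step 2, $a^{-j}g^{-1}\Pi\to\Pi_0$. Since $a^{-j}$ is dilation by $2^{-j}$, the boundary of $g^{-1}\Pi$ is an affine $k$-plane parallel to $\R^k$. That is,
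\begin{equation}\label{attach}
\Pi=gv\Pi_0\qquad\text{for some }v\in V.
\end{equation}
Let $\mathcal P$ be the countable $\Gamma$-invariant set of $(k+1)$-planes spanned by limit sets of finitely generated subgroups of $\Gamma$. The set of $\Gamma g$ for which \eqref{attach} holds with some $\Pi\in\mathcal P$ is $U$-invariant and has positive measure. So it has full measure.

If \eqref{attach} holds for two different planes of $\mathcal P$, their boundaries meet exactly in $g\infty$. This confines $\Gamma g$ to countably many $P$-orbits, which are null. So $v$ and the $\Gamma$-orbit of $\Pi$ are well defined $U$-invariant measurable functions almost everywhere. By ergodicity they are constant.

Thus $\mu v$ is carried by one orbit of the stabilizer of $\Pi_0$, and hence by one orbit of its identity component $L$. Letting $\e\to0$ in \eqref{expo} shows that the stabilizer of $\Pi$ in $\Gamma$ has critical exponent $k$. This proves (2) and (3), with the group $vLv^{-1}$.
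\end{proof}

\section{Nilpotent covers and joinings}

\subsection{The horospherical case}
Here $H=\SO^\circ(k+1,1)$ with $k\ge1$, and $U$ is its horospherical subgroup. We now allow $C$ to be any compact Lie group. Subscripts $H$ and $C$ denote projections. Proposition \ref{regular}, Lemma \ref{cusp} and the case $w_i=0$ of Lemma \ref{transport} hold with the same proofs for $H\times C$ in place of $G$.

\begin{prop}\label{horo}
Let $\Delta_0<H\times C$ be a torsion-free lattice, and let $\Delta\triangleleft\Delta_0$ have nilpotent quotient. Let $\mu$ be a $U$-invariant ergodic Radon measure on $\Delta\ba(H\times C)$. Suppose that almost every point is non-cuspidal, and that $\mu(EU_T)=T^{o(1)}$ for some compact set $E$ of positive measure. Then $\mu$ is $H$-invariant.
\end{prop}

\begin{proof}
By Proposition \ref{regular} and Lemma \ref{cusp}(2), there are $x$ and $j_i\to\infty$ such that $\lambda_{x,j_i}\to\Leb\otimes\mu$ and
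\[
xa^{j_i}=\Delta\gamma_ih_i,\qquad\gamma_i\in\Delta_0,\quad h_i\to h\in H\times C .
\]
Let $\Delta_1<\Delta_0$ be the preimage of the center of $\Delta_0/\Delta$. It acts by deck transformations, and for $\gamma\in\Delta_1$,
\[
(\gamma x)a^{j_i}=\Delta\gamma_i\gamma h_i=xa^{j_i}\,h_i^{-1}\gamma h_i .
\]
Apply Lemma \ref{transport} to $x$ and $\gamma x$, with $\mu'=\gamma_*\mu$ and $m_i'=m_i$. With $\ell=h^{-1}\gamma h$, it gives
\begin{equation}\label{deck}
\gamma_*\mu=\mu\,z_\ell(s)\qquad\text{whenever }\ell(s)\ne\infty .
\end{equation}

The group $\Delta$ is non-elementary, so we can choose $\gamma\in\Delta$ with $\ell(\infty)\ne\infty$. Up to similarities, $\ell_H$ is then the inversion in the unit sphere. The derivative of that inversion at $s$ is $|s|^{-2}$ times the reflection in $s^\perp$. So the elements $z_\ell(s)z_\ell(s')^{-1}$ generate $AM_H$, and $\mu$ is $AM_H$-invariant.

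Replace $\mu$ by $\mu h_C^{-1}$, and let $\tilde\mu$ be its lift to $H\times C$. Then \eqref{deck} becomes
\begin{equation}\label{deck2}
\gamma_*\tilde\mu=\tilde\mu\,\gamma_C\qquad(\gamma\in\Delta_1).
\end{equation}
We finish by induction on the nilpotency class of $\Delta_0/\Delta$, for all $C$ at once.

\textbf{\textit{Case 1}}. Assume $\Delta=\Delta_0$. The projection of $\tilde\mu$ to $H$ is invariant under a lattice on the left and under $AM_HU$ on the right. So it is given by an invariant conformal density of dimension $k$. Its total mass function is positive and harmonic on a manifold of finite volume, hence constant. The density is therefore Lebesgue, and the projection is a Haar measure.

It follows that the right convolution of $\mu$ with a continuous function on $C$ has a bounded $U$-invariant density with respect to the finite Haar measure. By Moore's theorem \cite{Mo}, a $U$-invariant vector in a unitary representation of $H$ is $H$-invariant. Letting the function run through an approximate identity, we see that $\mu$ is $H$-invariant.

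\textbf{\textit{Case 2}}. Assume $\Delta\ne\Delta_0$. Embed $\Delta_0$ as a lattice in $H\times C\times C$ by $\gamma\mapsto(\gamma_H,\gamma_C,\gamma_C)$. Let $\hat\mu$ be the image of the product of $\tilde\mu$ with the Haar probability measure of $C$ under
\[
((g,c),c')\mapsto(g,cc',c').
\]
By \eqref{deck2}, $\hat\mu$ is left $\Delta_1$-invariant. So it defines a $U$-invariant Radon measure on $\Delta_1\ba(H\times C\times C)$.

Its projection to $(\Delta_1)_H\ba H$ is induced by the projection of $\tilde\mu$ to $H$. This projected measure is ergodic, and it inherits the hypotheses on $\mu$. By the ratio ergodic theorem, almost every $U$-ergodic component of $\hat\mu$ projects to a multiple of it. The fibers are compact, so these components satisfy the hypotheses as well. Since $\Delta_0/\Delta_1$ has smaller nilpotency class, they are $H$-invariant. Hence so are $\hat\mu$ and $\mu$.
\end{proof}

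\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{atom}, we may assume that almost every point is non-cuspidal. By Theorem \ref{general}, after a conjugation and an enlargement of $U$, the measure $\mu$ is carried by $\Gamma\ba\Gamma L$, where $L=H\times C$ and $U$ is horospherical in $H$. Moreover $\Delta=\Gamma\cap L$ has critical exponent $k$. We claim that $\Delta_0=\Gamma_0\cap L$ is a lattice in $L$. This is clear if $L=G$.

Suppose that $\Gamma_0$ is arithmetic. Then it is commensurable with the image of the integer points of a $\mathbb Q$-group $\mathbf G$ under a surjection $\mathbf G(\R)^\circ\to G$ with compact kernel. Let $\mathbf L$ be the identity component of the Zariski closure of the integer points lying over $\Delta$. It is defined over $\mathbb Q$, and the image of $\mathbf L(\R)^\circ$ lies in $L$. Since $\delta(\Delta)=k$, the group $\Delta_H$ is Zariski dense in $H$. So this image projects onto $H$, and it contains $H$ because $C$ is compact. Thus $\mathbf L(\R)^\circ$ is an almost direct product of a simple group and a compact group, and $\mathbf L$ has no nontrivial $\mathbb Q$-character. By Borel and Harish-Chandra \cite{BH}, $\mathbf L(\Z)$ is a lattice in $\mathbf L(\R)$. The claim follows.

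Suppose that $n=3$ and $L=\PSL_2(\R)$. Solan's theorem \cite{So} states that for every geometrically finite $\Gamma_0<\SL_2(\mathbb C)$ there is $\e_0>0$ such that each group $\SL_2(\R)\cap g\Gamma_0g^{-1}$ is either a lattice in $\SL_2(\R)$ or has critical exponent at most $1-\e_0$. Since $\delta(\Delta_0)=1$, the claim follows again.

The orbit $\Gamma_0\ba\Gamma_0L$ has finite volume and is therefore closed. So $\Delta\ba L$ embeds in $X$ as a closed orbit. The quotient $\Delta_0/\Delta$ is nilpotent, and Proposition \ref{horo} shows that $\mu$ is $H$-invariant. Hence the lift of $\mu$ to $H\times C$ is the product of a Haar measure on $H$ with a measure on $C$ that is left invariant under the closure $C'$ of $\Delta_C$. By ergodicity, the latter is the invariant measure on one coset $C'c$. So $\mu$ is the invariant measure on the closed orbit of $\Gamma c$ under $H\times c^{-1}C'c$.
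\end{proof}

\begin{proof}[Proof of Theorem \ref{join}]
Put $G=\PSL_2(\R)^2$, $\Gamma_0=\Lambda_1\times\Lambda_2$ and $\Gamma=\Gamma_1\times\Gamma_2$. We may assume that $\Gamma_0$ has algebraic entries. Let $L=H$ be the diagonal subgroup, let $U$ and $A$ be its usual subgroups, and let $k=1$. Let $N$, $N^-$ and $P$ be the products of the corresponding subgroups of the two factors. Put $V=\{(u_s,u_{-s})\}$ and $\mathfrak r=\{(w,-w)\}$.

Lemma \ref{haar}, applied to the first marginal, shows that $\mu$ is tempered. For almost every $\Gamma(g_1,g_2)$, the endpoints $g_i\infty$ avoid any given countable $\Gamma_i$-invariant set, since the marginals are Haar measures. The measure is not $N$-invariant. If it were, then for a compact set $K\subset X_1$ of positive measure, $\mu(K\times\cdot)$ would be a finite absolutely continuous horocycle invariant measure on $X_2$. This contradicts Moore's theorem, as $X_2$ has infinite volume.

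Proposition \ref{regular} applies unchanged, and Lemma \ref{cusp} applies to each coordinate. The normalization \eqref{normal}, Lemmas \ref{transport} and \ref{nodrift}, and Proposition \ref{cover} hold with the same proofs. One only replaces $p\pi p^{-1}$ by $p_1p_2^{-1}$ and $\pi$ by the identity matrix, lifting $p=(p_1,p_2)$ to $\SL_2(\R)^2$ near the identity.

In the proof of Theorem \ref{general}, planes are replaced by the graphs $\{(by,y):y\in\HH^2\}$ with $b\in\PSL_2(\R)$. Step 1 is unchanged, and the other steps read as follows.
\begin{itemize}
\item In Step 2, apply the proof of Lemma \ref{liouville} to the linear system $\gamma_1B=B\gamma_2$, where $(\gamma_1,\gamma_2)$ runs through the lifts of $\Sigma_j\cup\Sigma_{j+J}$ given by \eqref{gamma}. This yields $b_j$ with $\gamma_1=b_j\gamma_2b_j^{-1}$ for all these pairs, such that $a^{-j}g_1^{-1}b_jg_2a^j$ is $O(2^{-j/2})$-close to $e$.
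\item In Step 3, Lemma \ref{count} shows that the first projection of $\Delta_j$ has exponent greater than $1/2$. So it is non-elementary and has trivial centralizer. Hence $b_j=b$ is independent of $j$, and $b$ lies in a fixed countable set.
\item In Step 4, the convergence $a^{-j}g_1^{-1}bg_2a^j\to e$ means that $g_1^{-1}bg_2=u_s$ for some $s$. If this holds for two elements $b\ne b'$, then $g_2\infty$ is the fixed point of the parabolic element $b^{-1}b'$. This is a null event.
\end{itemize}
So $s$ and $\Gamma_1b\Gamma_2$ are constant almost everywhere, and $\mu$ is carried by the set
\[
\{(\Gamma_1h,\Gamma_2b^{-1}hu_s):h\in\PSL_2(\R)\}\cong\Delta\ba\PSL_2(\R),
\]
where $\Delta=\Gamma_1\cap b\Gamma_2b^{-1}$ is non-elementary. The lattice $\Gamma_0$ is arithmetic, so the argument in the proof of Theorem \ref{main} shows that $\Lambda_1\cap b\Lambda_2b^{-1}$ is a lattice. By Proposition \ref{horo}, $\mu$ is a Haar measure on $\Delta\ba\PSL_2(\R)$. Its marginals are locally finite, so $\Delta$ has finite index in $\Gamma_1$ and in $b\Gamma_2b^{-1}$.
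\end{proof}

\end{document}
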